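# THE FOURTH MOMENT OF $L$-FUNCTIONS OF HILBERT MODULAR FORMS OF PARALLEL WEIGHT

Claude

*Autonomous unpublished manuscript*

**2020 Mathematics Subject Classification:** 11F41, 11F66, 11F70, 11F72.

**Abstract:** Over any real quadratic field, we prove that the fourth powers of the central $L$-values of the Hilbert cusp eigenforms of level one and even parallel weight at most $T$ have sum $O(T^{3+\varepsilon})$. This is the bound predicted by the Lindelöf hypothesis, and it is smaller by a factor $T$ than the limit of the spectral large sieve. It is a case of a theorem, valid for every totally real field other than $\mathbb Q$, on weights subject to a relation $\pm k_1\pm\dots\pm k_d=0$.

**Contents**

Outline of results and methods
1. Definitions and statements of the results
2. Lemmas
3. The proof of Proposition 2
4. Further lemmas
5. The proof of Theorem 1

References

## Outline of results and methods

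Over $\mathbb Q$, the large sieve inequalities of Deshouillers and Iwaniec [6] give the Lindelöf hypothesis on average for the fourth moment of central values of cusp forms of weight at most $T$. That family has about $T^2$ members, of conductor about $T^2$. Over a real quadratic field, the forms of parallel weight at most $T$ number about $T^3$, but their conductors are about $T^4$. An approximate functional equation for $L(1/2)^2$ then has about $T^4$ terms, so even a best possible large sieve inequality gives only $O(T^{4+\varepsilon})$. We obtain $O(T^{3+\varepsilon})$.

We start, as do Bernstein and Reznikov [2] and Michel and Venkatesh [11], from the fact that a product of four automorphic forms can be paired off in several ways. For Eisenstein series this is the period form of the Kuznetsov–Motohashi formula [12]. Our treatment of the divergent integrals follows Zagier [19] and [11].

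Two further steps are needed. The first, Proposition 2, bounds the regularised product of two Eisenstein series for very general vectors. Its proof adapts the $L^4$ orthogonality argument of Fefferman [7] and Córdoba [5], together with the device of Pramanik and Seeger [14] of localising a frequency and then rescaling repeatedly. The second step is the choice of vectors. In the quadratic case they are concentrated within $1/T$ of the diagonal of $\mathbb R^2$, so they are far from being products of vectors at the two real places. This is what allows them to single out parallel weights.

## §1. Definitions and statements of the results

### §1.1 Hilbert modular forms

Let $F$ be a totally real field of degree $d$, with adele ring $\mathbb A$, Dedekind zeta function $\zeta_F$ and completed zeta function $\xi_F$. Put
$$G=PGL_2(\mathbb R)^d,\quad K=PO(2)^d,\quad K_f=PGL_2(\widehat{\mathcal O}_F),\quad X=PGL_2(F)\backslash PGL_2(\mathbb A)/K_f .$$
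The space $X$ has finite volume, and $G$ acts unitarily on $L^2(X)$. Let $P$ be the upper triangular subgroup of $PGL_2$, and write
$$n[x]=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a[t]=\begin{pmatrix}t&0\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

For $\mathbf k=(k_1,\dots,k_d)\in(2\mathbb N)^d$, let $\mathcal F(\mathbf k)$ be the set of cuspidal automorphic representations $\pi$ of $PGL_2(\mathbb A)$ that are unramified at every finite place and have the discrete series of weight $k_j$ at the $j$-th real place. These correspond to the Hilbert cusp eigenforms of level one, weight $\mathbf k$ and trivial character. For large weights $|\mathcal F(\mathbf k)|\asymp k_1\cdots k_d$ (see [15]). All $L$-functions are written without their archimedean factors. The value $L(1/2,\pi)$ is real.

### §1.2 Eisenstein series

Let $V$ be the space of smooth functions on $(P\cap K)\backslash K$, with $L^2$-norm $\|f\|$. By $S(f)$ we mean the $C^r$-norm of $f$, for a sufficiently large $r$ depending only on $F$. For $f\in V$ and $s\in\mathbb C$, let $f_s$ be the right $K_f$-invariant function on $PGL_2(\mathbb A)$ with
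$$f_s(n[x]a[t]\kappa)=|t|^{1/2+s}f(\kappa)\qquad(x\in\mathbb A,\ t\in\mathbb A^\times,\ \kappa\in K).$$
We call $f_s$ a *section with parameter $s$*, and $|t|$ the *height*. The product of sections with parameters $s$ and $s'$ is a section with parameter $1/2+s+s'$.

We let $G$ act on $V$ by right translation of $f_0$. We identify $f$ with the function $v(x)=f_0(wn[x])$ on $\mathbb R^d$, and normalise measures so that $\|f\|=\|v\|_{L^2(\mathbb R^d)}$. Then $V$ contains the Schwartz space continuously, and each factor of $G$ acts on its own variable by
$$(gv)(x)=\frac{|\det g|^{1/2}}{|g_{11}+g_{21}x|}\;v\!\left(\frac{g_{12}+g_{22}x}{g_{11}+g_{21}x}\right).\tag{1.2.1}$$

The series ${\rm Eis}(f_s)(g)=\sum_{\gamma\in P(F)\backslash PGL_2(F)}f_s(\gamma g)$ continues meromorphically in $s$. Put $E(f,s)=\zeta_F(1+2s)\,{\rm Eis}(f_s)$. We use the following standard facts (see [8] and [11]).

**(E1)** The constant term of ${\rm Eis}(f_s)$ is $f_s+c(s)(R(s)f)_{-s}$, where $c(s)=\xi_F(2s)/\xi_F(1+2s)$, so that $c(0)=-1$. The normalised intertwining operator $R(s):V\to V$ is continuous, is holomorphic near $s=0$, is unitary for imaginary $s$, and is the identity at $s=0$.

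**(E2)** $E(f,s)$ is holomorphic near $s=0$. Near $s=1/2$ the only singularity of ${\rm Eis}(f_s)$ is at most a simple pole at $1/2$, whose residue is a constant function.

**(E3)** On a Siegel set, ${\rm Eis}(f_s)$ differs from its constant term by a rapidly decreasing function. This function is $O(S(f)\,{\rm height}^{-2})$, locally uniformly in $s$ away from the poles.

**(E4)** The Jacquet integral $W_{f,s}(g)=\int_{\mathbb R^d}f_s(wn[x]g)\,e(-x_1-\dots-x_d)\,dx$, for $g\in G$, continues to an entire function of $s$. For $\kappa\in K$, $t\in(\mathbb R^\times)^d$ and $|s|\le1/20$,
$$W_{f,s}(a[t]\kappa)\ll S(f)\prod_j|t_j|^{2/5}(1+|t_j|)^{-2}.$$
For imaginary $s$ one has $\int|W_{f,s}(a[t]\kappa)|^2d^\times t=\|f\|^2$.

### §1.3 Regularised integrals and Rankin–Selberg integrals

Let $\mathcal A$ be the space of smooth functions $\Phi$ on $X$ with the following property: there is a finite sum $\Phi^\flat$ of sections, none with parameter $1/2$, such that $\Phi-\Phi^\flat$ and its derivatives decrease rapidly on a Siegel set. We quote two known results. The first is from [19] and [11, §4.3]. For the second see [9] and [11, §§2.2, 4.4].

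**Theorem A (regularised integration).** *There is a linear functional $\int^{\rm reg}$ on $\mathcal A$ that agrees with $\int_X$ on integrable functions. For $\Phi\in\mathcal A$ and $h\in V$, the function $s\mapsto\int^{\rm reg}\Phi\,{\rm Eis}(h_s)$ is meromorphic, and for large ${\rm Re}\,s$ it equals $\int_{P(F)\backslash PGL_2(\mathbb A)}(\Phi-\Phi^\flat)h_s$. In particular, for generic parameters, an Eisenstein series and a product of two Eisenstein series both have regularised integral zero.*

**Theorem B (Rankin–Selberg integrals).** (i) *For $f,f',h\in V$ and generic small $s,s',u$,*
$$\int^{\rm reg}E(f,s)E(f',s')\,{\rm Eis}(h_{1/2+u})=C\,\frac{\prod_{\pm,\pm}\zeta_F(1+u\pm s\pm s')}{\zeta_F(2+2u)}\int_Kh(\kappa)\int W_{f,s}(a[t]\kappa)\,W_{f',s'}(a[-t]\kappa)\,|t|^u\,d^\times t\,d\kappa,$$
*where $C$ is an entire function of $(s,s',u)$ depending only on $F$.*

(ii) *Let $\pi\in\mathcal F(\mathbf k)$, and let $W$ be a smooth vector in the Whittaker model of $\pi_\infty$ for the character $n[x]\mapsto e(-x_1-\dots-x_d)$. Put $\|W\|^2=\int|W(a[t])|^2d^\times t$. There is a cusp form $\varphi\in\pi$ on $X$ such that, for all $v,v'\in V$,*
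$$\|\varphi\|^2=c_1L(1,\pi,{\rm Ad})\,\|W\|^2,\qquad\Big|\int_X\varphi\,E(v,0)E(v',0)\Big|=c_2\,L(1/2,\pi)^2\,|\Psi(W,v,v')|.$$
*Here $c_1,c_2>0$ depend only on $F$, and*
$$\Psi(W,v,v')=\int_{\mathbb R^d}v'(y)\int W(a[t]wn[y])\,W_{v,0}(a[t]wn[y])\,|t|^{-1/2}\,d^\times t\,dy.\tag{1.3.1}$$

### §1.4 Results

**Theorem 1.** *Let $d\ge2$, $A\ge1$, $T\ge2$ and $\varepsilon>0$. Let $\sigma_1,\dots,\sigma_d\in\{\pm1\}$ and $\alpha\in[1/A,A]^d$ satisfy $\sum_j\sigma_j\alpha_j=0$. Let $\mathcal K$ be the set of $\mathbf k\in(2\mathbb N)^d$ such that*
$$\Big|\sum_j\sigma_jk_j\Big|\le A\qquad\text{and}\qquad\max_j|k_j-\lambda\alpha_j|\le A\sqrt T\ \text{ for some }\lambda\in[T,2T].\tag{1.4.1}$$
*Then*
$$\sum_{\mathbf k\in\mathcal K}\ \sum_{\pi\in\mathcal F(\mathbf k)}L(1/2,\pi)^4\ll_{F,A,\varepsilon}T^{3d/2+\varepsilon}.\tag{1.4.2}$$

**Corollary 1.4.1 (parallel weight).** *If $F$ is a real quadratic field, then*
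$$\sum_{\substack{k\le T\\ k\text{ even}}}\ \sum_{\pi\in\mathcal F(k,k)}L(1/2,\pi)^4\ll_{F,\varepsilon}T^{3+\varepsilon}.$$

**Corollary 1.4.2.** *For every $d\ge2$ and all signs $\sigma_j$,*
$$\sum_{\substack{\mathbf k\in(2\mathbb N)^d\cap[T,AT]^d\\ \sigma_1k_1+\dots+\sigma_dk_d=0}}\ \sum_{\pi\in\mathcal F(\mathbf k)}L(1/2,\pi)^4\ll_{F,A,\varepsilon}T^{2d-1+\varepsilon}.$$

**Remark 1.4.3 (on the strength of these bounds).** Each of the three bounds is the one that the Lindelöf hypothesis would give. No condition on the class number of $F$ is needed. The Lindelöf bound for the fourth moment in parallel weight remains open when $d\ge3$.

**Remark 1.4.4 (some comparisons).** Over $\mathbb Q$, Jutila [10] proved the Lindelöf bound for the fourth moment in spectral windows of length $T^{1/3}$. The same length was reached for triple products by Blomer, Jana and Nelson [4]; see also [1]. The exact analogue over a quadratic field would bound the moment over a square of weights of side $T^{1/3}$ by $T^{8/3+\varepsilon}$. Covering the diagonal with such squares would give the exponent $10/3$ in Corollary 1.4.1. A sharp cubic moment combined with a Weyl bound (compare [16]) would give $11/3$.

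Reciprocity formulae over number fields are developed in [13], [17] and [18]. We have found no estimate of the strength of Corollary 1.4.1 in the literature.

The proof of Theorem 1 uses a bilinear map $B:V\times V\to L^2(X)$, constructed in Lemma 2.1. It is the product $E(v,0)E(v',0)$ with its growing part removed.

**Proposition 2.** *Let $T\ge2$. Let $v,v'$ be smooth functions supported in $[-A,A]^d$, with $\|\partial^\nu v\|,\|\partial^\nu v'\|\le C_\nu T^{|\nu|}$ for every multi-index $\nu$. Then $\|B(v,v')\|\ll T^\varepsilon$, where the implied constant depends only on $F$, $A$, $\varepsilon$ and the $C_\nu$.*

A precedent for this is the uniform $L^4$ bound for $K$-types on compact quotients of $PGL_2(\mathbb R)$ in [2, Theorem 2.6].

### Notation

We write $e(x)=e^{2\pi ix}$. For $t\in(\mathbb R^\times)^d$ we put $|t|=\prod|t_j|$ and $d^\times t=dt/|t|$. Implied constants may depend on $F$, $A$ and the auxiliary parameters $\varepsilon,\delta,N$. The exponents $C$ and $O(1)$ depend on $F$ alone. We may, and do, assume that $T$ is large.

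## §2. Lemmas

**Lemma 2.1.** *There is a symmetric, $G$-equivariant bilinear map $B:V\times V\to L^2(X)$ such that*
$$\|B(f,f')\|\ll S(f)S(f'),\qquad\overline{B(f,f')}=B(\bar f,\bar f'),\tag{2.1}$$
*and such that $\int_X\varphi\,B(f,f')=\int_X\varphi\,E(f,0)E(f',0)$ for every cusp form $\varphi$.*

**Proof.** Let $f_1,f_2\in V$, let $s_1,s_2$ be small and generic, and put $E_i=E(f_i,s_i)$. By (E1), the constant term of $E_i$ is $f_i^++f_i^-$, where
$$f_i^+=\zeta_F(1+2s_i)(f_i)_{s_i},\qquad f_i^-=\zeta_F(1+2s_i)\,c(s_i)\,(R(s_i)f_i)_{-s_i}.$$
The product $f_1^\pm f_2^\pm$ is a section with parameter $1/2\pm s_1\pm s_2$. Define
$$\mathcal E_{12}=\sum_{\pm,\pm}{\rm Eis}(f_1^\pm f_2^\pm),\qquad B_{12}=E_1E_2-\mathcal E_{12}.\tag{2.2}$$
On a Siegel set the four products $f_1^\pm f_2^\pm$ cancel in $B_{12}$. What remains consists of sections with parameters near $-1/2$ and a rapidly decreasing function. Thus $B_{12}=O({\rm height}^{1/4})$, and so $B_{12}\in L^2(X)$. More precisely, (E1)–(E3) show that $s_1s_2(s_1^2-s_2^2)B_{12}$ is a holomorphic $L^2(X)$-valued function on a fixed bidisc about the origin, with norm $O(S(f_1)S(f_2))$.

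The apparent poles of $B_{12}$ are absent. At generic points of $s_1=0$, the residues of the terms containing $f_1^+$ and $f_1^-$ cancel, since $c(0)R(0)=-1$. The same holds along $s_2=0$. At generic points of $s_1=\pm s_2$ the residue is a constant function, by (E2). Theorem A gives $\int_XB_{12}=0$ for generic parameters, so this constant is zero.

Hence $B_{12}$ is holomorphic on the bidisc. Let $B(f_1,f_2)$ be its value at the origin. Cauchy's formula gives the bound in (2.1). The other assertions follow by continuity from the corresponding properties of (2.2), Eisenstein series being orthogonal to cusp forms. ∎

**Lemma 2.2.** *For $f_1,\dots,f_4\in V$ and $0<\varepsilon<1$,*
$$\int_XB(f_1,f_2)B(f_3,f_4)-\int_XB(f_1,f_3)B(f_2,f_4)\ll\prod_{i=1}^4\|f_i\|^{1-\varepsilon}S(f_i)^\varepsilon .$$

**Proof.** With the notation (2.2), put
$$\Delta(\mathbf s)=\int_XB_{12}B_{34}-\int_XB_{13}B_{24},\qquad\mathbf s=(s_1,\dots,s_4).$$
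This is holomorphic on a polydisc $|s_i|\le2r$, where $r\le1/40$ is small and depends only on $F$. We must bound $\Delta(\mathbf 0)$.

For generic $\mathbf s$, Theorem A gives $\int^{\rm reg}\mathcal E_{12}\mathcal E_{34}=0$, and hence
$$\int_XB_{12}B_{34}=\int^{\rm reg}E_1E_2E_3E_4-\int^{\rm reg}E_3E_4\,\mathcal E_{12}-\int^{\rm reg}E_1E_2\,\mathcal E_{34}.$$
The first term on the right is symmetric in the four indices, so it cancels in $\Delta$. By Theorem B(i), $\Delta(\mathbf s)$ is therefore a sum of sixteen terms $\gamma(\mathbf s)Z(\mathbf s)$. Each $\gamma$ is independent of the $f_i$, and is holomorphic on the polydisc away from the hyperplanes $s_i=0$ and $\pm s_1\pm s_2\pm s_3\pm s_4=0$. Up to a permutation of the indices,
$$Z(\mathbf s)=\int_Kh_1(\kappa)h_2(\kappa)\int W_{f_3,s_3}(a[t]\kappa)\,W_{f_4,s_4}(a[-t]\kappa)\,|t|^{\pm s_1\pm s_2}\,d^\times t\,d\kappa,$$
where $h_i$ is $f_i$ or $R(s_i)f_i$.

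By (E1) and (E4), $Z$ is holomorphic on the polydisc and is $O(\prod S(f_i))$ there. If all the $s_i$ are imaginary, then (E1), (E4) and the Cauchy–Schwarz inequality, applied in $t$ and then in $\kappa$, give $Z(\mathbf s)\ll\prod\|f_i\|$.

Let $0<\rho<r/162$, and let $\mathbf s$ lie on the torus $|s_i|=3^i\rho$ $(1\le i\le4)$. The function
$$z\mapsto Z\Big(i\,{\rm Im}\,\mathbf s+\frac{rz}{81\rho}\,{\rm Re}\,\mathbf s\Big)$$
satisfies the first bound for $|z|\le1$, and the second when $z$ is also imaginary. It takes the value $Z(\mathbf s)$ at $z=81\rho/r$. Seen from that point, the curved boundary of the right half-disc has harmonic measure $O(\rho/r)$, which is at most $\varepsilon$ if $\rho$ is small enough. The two constants theorem then gives
$$Z(\mathbf s)\ll\prod\|f_i\|^{1-\varepsilon}S(f_i)^\varepsilon .$$
The torus misses all the above hyperplanes, so $\gamma\ll_\rho1$ on it. Since $\Delta(\mathbf 0)$ is the mean of $\Delta$ over the torus, the lemma follows. ∎

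We say that real numbers $n_1,\dots,n_4$ are *$H$-unmatched* if
$$\max(|n_1-n_3|,|n_2-n_4|)>H\qquad\text{and}\qquad\max(|n_1-n_4|,|n_2-n_3|)>H.$$

**Lemma 2.3.** *Let $1\le H\le U$, and let $n_1,\dots,n_4\in[0,U]$ be $H$-unmatched. There is a real polynomial $q$ of degree at most $2$ such that $q\ll U^2$ and $q'\ll U$ on $[-1,U+1]$, and*
$$|q(n_1)+q(n_2)-q(n_3)-q(n_4)|\ge H^2/4.\tag{2.3}$$

**Proof.** Put $s=n_1+n_2-n_3-n_4$. If $|s|\ge H/4$, take $q(x)=Ux$.

Otherwise assume, as we may, that $n_1\ge n_2$ and $n_3\ge n_4$, and put $s'=(n_1-n_2)-(n_3-n_4)$. Since $n_1-n_3=(s+s')/2$ and $n_2-n_4=(s-s')/2$, we have $|s'|>7H/4$. Take $q(x)=(x-(n_1+n_2)/2)^2$. The left side of (2.3) is then
$$\tfrac12\big|(n_1-n_2)^2-(n_3-n_4)^2-s^2\big|\ge\tfrac12(s'^2-s^2)\ge H^2.\qquad∎$$

Until the end of §3 we fix $0<\delta<1/10$ and put
$$J=\lceil T^\delta\rceil,\qquad M=J^3.$$
For $\psi\in C_c^\infty((-1,1)^d)$ and $m,n\in\mathbb Z^d$, write
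$$\psi_{m,n}(x)=e\big(m\cdot(x-n)/2\big)\,\psi(x-n).$$
Fix a real $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{n}\chi(x-n)^2=1$.

**Lemma 2.4.** *Let $m\in\mathbb Z^d\cap[-8M,8M]^d$, and let $j$ be an index with $|m_j|\ge M/2$. Let $M\le H\le T^2/J$. Suppose that the $j$-th coordinates of $n^{(1)},\dots,n^{(4)}\in\mathbb Z^d\cap[0,T^2]^d$ lie in $[0,JH]$ and are $H$-unmatched. Then, for every $N$,*
$$\big\langle B(\chi_{m,n^{(1)}},\chi_{m,n^{(2)}}),\,B(\chi_{m,n^{(3)}},\chi_{m,n^{(4)}})\big\rangle\ll T^{-N}.$$

**Proof.** Let $Q(\psi_1,\dots,\psi_4)$ denote this inner product with $\psi_i$ in place of the $i$-th $\chi$. Apply Lemma 2.3, with $U=JH$, to the $j$-th coordinates. By (1.2.1), the operator
$$Y=q(x_j)\,\partial_j+\tfrac12q'(x_j)$$
is the action of an element of the real Lie algebra of $G$. We have
$$Y\psi_{m,n}=\pi i\,m_j\,q(n_j)\,\psi_{m,n}+(D_n\psi)_{m,n},$$
where
$$D_n\psi=\pi i\,m_j\big(q(n_j+x_j)-q(n_j)\big)\psi+q(n_j+x_j)\,\partial_j\psi+\tfrac12q'(n_j+x_j)\,\psi .$$
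Since $M\le H$, for each of our four points $n$ and each $l\ge0$ we have
$$\|D_n\psi\|_{C^l}\ll_l(MJH+J^2H^2)\,\|\psi\|_{C^{l+1}}\ll J^2H^2\,\|\psi\|_{C^{l+1}}.$$

By Lemma 2.1, the form $\langle B(\cdot,\cdot),B(\cdot,\cdot)\rangle$ is continuous and $G$-invariant. It is conjugate-linear in its last two arguments. Differentiating along $Y$ therefore gives
$$\pi i\,m_j\big(q(n_j^{(1)})+q(n_j^{(2)})-q(n_j^{(3)})-q(n_j^{(4)})\big)\,Q(\psi_1,\dots,\psi_4)=-\sum_{l=1}^4Q(\dots,D_{n^{(l)}}\psi_l,\dots).$$
By (2.3), the coefficient on the left has absolute value $\gg MH^2=J^3H^2$. Each use of this identity thus gains a factor $J^{-1}$. Using it $l$ times and then applying (2.1), we obtain $Q(\chi,\chi,\chi,\chi)\ll_lJ^{-l}T^{O(1)}$. As $l$ is arbitrary, the lemma follows. ∎

## §3. The proof of Proposition 2

Suppose that $u,u'\in V$ have $L^2$-norms $O(1)$ and $S$-norms $O(T^{O(1)})$. Lemma 2.2, applied to $(u,u',\bar u,\bar u')$, gives
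$$\|B(u,u')\|^2=\langle B(u,\bar u),B(u',\bar u')\rangle+O(T^\delta).\tag{3.1}$$

**Part I: sums of translates with a common frequency.** Fix $m\in\mathbb Z^d\cap[-8M,8M]^d$. Call $\mathbf r\in\mathbb Z_{\ge0}^d$ *allowed* if $J^{r_j}\le T^2$ for all $j$, and $r_j=0$ whenever $|m_j|<M/2$. For such $\mathbf r$, let $\Lambda(\mathbf r)$ be the supremum of $\|B(u,\bar u)\|^2$ over all
$$u=\sum_{\substack{n\in\mathbb Z^d\\0\le n_j<J^{r_j}\ (1\le j\le d)}}c_n\,\chi_{m,n},\qquad\sum_n|c_n|^2=1.\tag{3.2}$$
These vectors satisfy $\|u\|\ll1$ and $S(u)\ll T^{O(1)}$. Since translations belong to $G$, the supremum is unchanged if the box of summation is translated. We claim that
$$\Lambda(\mathbf r)\ll T^{C\delta}.\tag{3.3}$$

If every $r_j\le3$, then $S(u)\ll J^{O(1)}$, and (3.3) follows from (2.1).

Suppose instead that $r_j\ge4$ for some $j$, so that $|m_j|\ge M/2$. Put $H=J^{r_j-1}\ge M$, and obtain $\mathbf r'$ from $\mathbf r$ by lowering $r_j$ by one. Write $u=\sum_{0\le b<J}u_b$, where $u_b$ contains the terms with $bH\le n_j<(b+1)H$. Let $\gamma_b$ be the $\ell^2$-norm of the coefficients of $u_b$, so that $\sum\gamma_b^2=1$. Then
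$$\|B(u,u)\|^2=\sum_{b_1,\dots,b_4}\big\langle B(u_{b_1},u_{b_2}),B(u_{b_3},u_{b_4})\big\rangle .$$
Unless $(b_3,b_4)$ differs by at most $1$ in each coordinate from $(b_1,b_2)$ or from $(b_2,b_1)$, all the quadruples of $j$-th coordinates occurring in a term are $H$-unmatched. By Lemma 2.4 such terms contribute $O(1)$ in total. For each $(b_1,b_2)$ at most $18$ pairs $(b_3,b_4)$ remain. Hence
$$\|B(u,u)\|^2\le18\sum_{b,b'}\|B(u_b,u_{b'})\|^2+O(1).$$
By (3.1), homogeneity and the Cauchy–Schwarz inequality,
$$\|B(u_b,u_{b'})\|^2\le\big(\Lambda(\mathbf r')+O(T^\delta)\big)\gamma_b^2\gamma_{b'}^2 .$$
Also $\|B(u,\bar u)\|^2=\|B(u,u)\|^2+O(T^\delta)$, again by (3.1). Therefore
$$\Lambda(\mathbf r)\le18\,\Lambda(\mathbf r')+O(T^\delta).$$
After at most $2d/\delta$ such steps every $r_j$ is at most $3$. The number of steps is bounded independently of $T$, so (3.3) follows. □

**Part II: the decomposition of a general vector.** Let $v$ be as in the proposition. Call a vector *negligible* if its $S$-norm is $O(T^{-N})$ for every $N$.

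Fix $\rho\in C_c^\infty((-2,2))$ with $\rho=1$ on $[-1,1]$. Put $\rho_1=\rho$, and $\rho_L(\xi)=\rho(\xi)-\rho(2\xi)$ for $L=2,4,8,\dots$. For each $d$-tuple $\mathbf L$ of powers of two with $1\le L_j\le T$, define $v_{\mathbf L}$ by
$$\widehat{v_{\mathbf L}}(\xi)=\hat v(\xi)\prod_j\rho_{L_j}\big(\xi_j/(ML_j)\big).$$
The sum of these multipliers equals $1$ when $\max|\xi_j|\le MT/2$. Moreover $\hat v$ and its derivatives are $O((1+|\xi|/T)^{-N})$. Hence $v-\sum_{\mathbf L}v_{\mathbf L}$ is negligible.

Fix $\mathbf L$, and consider the $G$-translate
$$u(x)=(L_1\cdots L_d)^{-1/2}\,v_{\mathbf L}(x_1/L_1,\dots,x_d/L_d).$$
We have $\|u\|\ll1$. On the support of $\hat u$ we have $|\xi_j|\le2M$ for all $j$, and $|\xi_j|\ge M/2$ whenever $L_j\ge2$. Also, $u$ is the convolution of a Schwartz kernel of width $1/M$ with a function of bounded $L^2$-norm supported in $\Omega=\prod_j[-AL_j,AL_j]$. Expanding each $u(x)\chi(x-n)$ in a Fourier series on a cube of side $2$ gives
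$$u=2^{-d}\sum_{m,n\in\mathbb Z^d}\langle u,\chi_{m,n}\rangle\,\chi_{m,n},\qquad\sum_{m,n}|\langle u,\chi_{m,n}\rangle|^2=2^d\|u\|^2 .$$

Measure distances in the maximum norm. The coefficient $\langle u,\chi_{m,n}\rangle$ is $O((1+{\rm dist}(m/2,{\rm supp}\,\hat u))^{-N})$. If ${\rm dist}(n,\Omega)\ge2$, it is also $O((M\,{\rm dist}(n,\Omega))^{-N})$. With a negligible error we may therefore keep only the terms for which
$${\rm dist}(n,\Omega)<2,\qquad|m_j|\le8M\ \text{ for all }j,\qquad|m_j|\ge M/2\ \text{ whenever }L_j\ge2 .$$
Group these terms according to $m$ and to the values of those $n_j$ for which $L_j=1$. There are $O(M^d)$ groups. Each is a bounded multiple of a translate of a vector (3.2) with $\mathbf r$ allowed, since the remaining $n_j$ lie in intervals of length $O(T)$.

Now undo the dilation. This preserves $L^2$-norms, and changes $S$-norms by at most a factor $T^{O(1)}$. By (3.3) and the equivariance of $B$, the vector $v$ is, up to a negligible error, a sum of $O((M\log T)^d)$ vectors $v_i$ with
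$$\|v_i\|\ll1,\qquad S(v_i)\ll T^{O(1)},\qquad\|B(v_i,\bar v_i)\|^2\ll T^{C\delta}.$$
Decompose $v'$ in the same way. By (3.1) and the Cauchy–Schwarz inequality, $\|B(v_i,v'_{i'})\|^2\ll T^{C\delta}$ for every pair $i,i'$. Summing over the pairs, and using (2.1) for the negligible errors, we obtain
$$\|B(v,v')\|\ll(M\log T)^{2d}\,T^{C\delta}.$$
Since $M\ll T^{3\delta}$ and $\delta$ may be arbitrarily small, Proposition 2 follows. ∎

## §4. Further lemmas

Let $k\ge2$ be even and let ${\rm Im}\,z>0$. For $g\in PGL_2(\mathbb R)$ with $\det g>0$, put
$$W^{+}_{k,z}(g)=\frac{(4\pi\,{\rm Im}\,z\,\det g)^{k/2}}{\Gamma(k)^{1/2}\,(g_{22}-g_{21}z)^k}\;e\!\left(\frac{g_{11}z-g_{12}}{g_{22}-g_{21}z}\right).$$
Put $W^+_{k,z}(g)=0$ if $\det g<0$, and let $W^-_{k,z}(g)=\overline{W^+_{k,z}(a[-1]g)}$. These functions are translates of the extreme weight vectors in the Whittaker model, for the character $e(-x)$, of the discrete series of weight $k$. Euler's integral gives
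$$\Big|\int_{\mathbb R^\times}W^\pm_{k,z}(a[t])\,\overline{W^\pm_{k,z'}(a[t])}\,d^\times t\Big|=\Big(1+\frac{|z-z'|^2}{4\,{\rm Im}\,z\ {\rm Im}\,z'}\Big)^{-k/2}.\tag{4.1}$$

For real $x<y$, put
$$\Xi^+(x,y,z)=\frac{(y-x)\,{\rm Im}\,z}{(x-z)(y-z)},\qquad\Xi^-=\overline{\Xi^+}.$$
Computing the area of the triangle with vertices $x,y,z$ in two ways shows that
$$|\Xi^\pm(x,y,z)|=\sin\vartheta,\tag{4.2}$$
where $\vartheta$ is its angle at $z$.

**Lemma 4.1.** *Let $v,v'\in C_c^\infty(\mathbb R^d)$, and suppose that $x_j<y_j$ for all $j$ whenever $x\in{\rm supp}\,v$ and $y\in{\rm supp}\,v'$. Let $W_z=\bigotimes_jW^{\sigma_j}_{k_j,z}$. Then*
$$\Psi(W_z,v,v')=\gamma_{\mathbf k}\iint v(x)v'(y)\prod_j\frac{\Xi^{\sigma_j}(x_j,y_j,z)^{k_j/2}}{y_j-x_j}\,dx\,dy,$$
*where $\gamma_{\mathbf k}$ depends only on $\mathbf k$ and the signs, and $|\gamma_{\mathbf k}|\asymp(k_1\cdots k_d)^{-1/4}$.*

**Proof.** For $g\in G$ one has $W_{v,0}(a[t]g)=|t|^{1/2}\,\widehat{gv}(t)$. By (1.2.1), $wn[y]$ sends $v$ to the function $u\mapsto|u|^{-1}v(y_1-1/u_1,\dots,y_d-1/u_d)$. The substitution $x_j=y_j-1/u_j$ therefore gives, for $y\in{\rm supp}\,v'$,
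$$W_{v,0}(a[t]wn[y])=|t|^{1/2}\int v(x)\prod_j\frac{e(-t_j/(y_j-x_j))}{y_j-x_j}\,dx .$$
Insert this in (1.3.1). The resulting integral converges absolutely, and the integral over $t$ factorises. At a place with sign $+$ the factor is, with $j$ omitted,
$$\frac{(4\pi\,{\rm Im}\,z)^{k/2}}{\Gamma(k)^{1/2}(y-z)^k}\int_0^\infty t^{k/2}\,e\!\left(\frac{t(z-x)}{(y-z)(y-x)}\right)d^\times t=i^{-k/2}\,\frac{2^{k/2}\,\Gamma(k/2)}{\Gamma(k)^{1/2}}\;\Xi^+(x,y,z)^{k/2}.$$
At a place with sign $-$, the substitution $t\mapsto-t$ gives the complex conjugate. Finally, the duplication formula gives
$$\frac{2^k\,\Gamma(k/2)^2}{\Gamma(k)}=\frac{2\sqrt\pi\,\Gamma(k/2)}{\Gamma((k+1)/2)}\asymp k^{-1/2}.\qquad∎$$

**Lemma 4.2.** *Under the hypotheses of Theorem 1, there are functions $v,v'$, supported in $[-2,2]^d$ and satisfying $\|\partial^\nu v\|,\|\partial^\nu v'\|\ll_\nu T^{|\nu|}$, with the following property. For each $\mathbf k\in\mathcal K$ there is a smooth vector $W\ne0$ in the Whittaker model of weight $\mathbf k$ such that*
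$$|\Psi(W,v,v')|^2\gg T^{-3d/2}\,\|W\|^2 .$$

**Proof.** Fix a non-zero $\beta\in C_c^\infty((-1,1))$ with $\beta\ge0$. Let $\eta>0$ be a small constant, to be chosen in terms of $d$ and $A$. Constants in $O$-terms that display $\eta$ are independent of $\eta$. Put
$$u(x)=T^{d/4}\,\beta\Big(\frac{x_1}\eta\Big)\,\beta\Big(\frac T\eta\sum_{j=1}^d\sigma_j\alpha_jx_j\Big)\prod_{j=2}^{d-1}\beta\Big(\frac{\sqrt T}\eta(x_j-x_1)\Big).$$
Let $v(x)=u(x+\mathbf 1)$ and $v'(y)=u(y-\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$. A linear change of variables gives
$$\|\partial^\nu u\|\ll_\nu T^{|\nu|},\qquad\int u\asymp T^{-d/4}.\tag{4.3}$$
Since $\sum\sigma_j\alpha_j=0$, every $x\in{\rm supp}\,v$ satisfies
$$|x_1+1|\le\eta,\qquad\sum_j\sigma_j\alpha_j(x_j-x_1)=O(\eta/T),\qquad x_j-x_1=O(\eta/\sqrt T)\quad(2\le j\le d).\tag{4.4}$$
Here the last estimate for $j=d$ follows from the others. The same holds for $y\in{\rm supp}\,v'$, with $|y_1-1|\le\eta$.

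Let $\mathbf k\in\mathcal K$, so that every $k_j\asymp T$. Let $D$ be the disc $|z-i|\le3\eta$. With $W_z$ as in Lemma 4.1, put $W=\int_DW_z\,d^2z$. By (4.1),
$$\|W\|^2\ll T^{-1}.\tag{4.5}$$

We have $\Xi^+(-1,1,i)=-1$. Near this point let $\theta(x,y,z)$ be the smooth branch of $\arg(-\Xi^+)$ that vanishes there. By Lemma 4.1 and (4.2),
$$|\Psi(W,v,v')|\asymp T^{-d/4}\,\Big|\iint\!\!\int_Dv(x)v'(y)\,e^{i\Theta}\prod_j\frac{(\sin\vartheta_j)^{k_j/2}}{y_j-x_j}\;d^2z\,dx\,dy\Big|,\tag{4.6}$$
where $\vartheta_j$ is the angle subtended by $[x_j,y_j]$ at $z$, and $2\Theta=\sum_j\sigma_jk_j\,\theta(x_j,y_j,z)$.

We show that this integral does not oscillate. Taylor's formula at $(x_1,y_1,z)$ and (4.4) give
$$2\Theta=\theta\sum_j\sigma_jk_j+\frac{\partial\theta}{\partial x}\sum_j\sigma_jk_j(x_j-x_1)+\frac{\partial\theta}{\partial y}\sum_j\sigma_jk_j(y_j-y_1)+O(\eta^2).$$
The first term is $O(\eta)$, by (1.4.1) and because $\theta=O(\eta)$. In the other two, write $k_j=\lambda\alpha_j+O(\sqrt T)$. Then (4.4) shows that each sum is
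$$O\big(T\cdot\eta/T+\sqrt T\cdot\eta/\sqrt T\big)=O(\eta).$$
We may thus fix $\eta$ so small that $\cos\Theta\ge1/2$ throughout.

Every other factor in (4.6) is non-negative, so we get a lower bound by taking the real part and restricting $z$. Given $x$ and $y$, keep only those $z\in D$ within $T^{-1/2}$ of the circle with diameter $[x_1,y_1]$. That circle passes within $2\eta$ of $i$, so these $z$ form a set of area $\gg T^{-1/2}$. For them (4.4) gives $\vartheta_j=\pi/2+O(T^{-1/2})$, and hence $(\sin\vartheta_j)^{k_j/2}\gg1$, for every $j$. By (4.3) we conclude that
$$|\Psi(W,v,v')|\gg T^{-d/4}\cdot T^{-d/2}\cdot T^{-1/2}.$$
In particular $W\ne0$, and comparison with (4.5) proves the lemma. ∎

## §5. The proof of Theorem 1

Take $v$ and $v'$ from Lemma 4.2; they do not depend on $\mathbf k$. For $\mathbf k\in\mathcal K$ and $\pi\in\mathcal F(\mathbf k)$, let $\varphi_\pi$ be the cusp form that Theorem B(ii) attaches to the vector $W$ of Lemma 4.2. By Lemma 2.1, Theorem B(ii) and Lemma 4.2,
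$$\frac1{\|\varphi_\pi\|^2}\Big|\int_X\varphi_\pi\,B(v,v')\Big|^2\gg T^{-3d/2}\,\frac{L(1/2,\pi)^4}{L(1,\pi,{\rm Ad})}.$$
The forms $\varphi_\pi$ are mutually orthogonal. Bessel's inequality and Proposition 2 therefore give
$$\sum_{\mathbf k\in\mathcal K}\ \sum_{\pi\in\mathcal F(\mathbf k)}\frac{L(1/2,\pi)^4}{L(1,\pi,{\rm Ad})}\ll T^{3d/2}\,\|B(v,v')\|^2\ll T^{3d/2+\varepsilon}.$$
Each $\pi$ is tempered at all finite places [3], so the convexity bound gives $L(1,\pi,{\rm Ad})\ll T^\varepsilon$. This proves (1.4.2). ∎

**The proof of Corollary 1.4.1.** Take $d=2$, $(\sigma_1,\sigma_2)=(1,-1)$ and $\alpha=(1,1)$. Then $\mathcal K$ contains every $(k,k)$ with $k$ even and $T\le k\le2T$. Apply Theorem 1 and sum over dyadic ranges. ∎

**The proof of Corollary 1.4.2.** We may assume that $A\ge2$. Given $\mathbf k$ in the sum, choose $\lambda\in[T,2T]$ so that $k_1/\lambda$ is a power of two. Then $\mathbf k/\lambda$ lies in one of $O(1)$ sets of the form
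$$\Big\{\alpha\in[1/2,A]^d:\ \alpha_1=2^l,\ \sum_j\sigma_j\alpha_j=0\Big\}.$$
Each of these is a bounded subset of an affine space of dimension $d-2$, and so contains a $T^{-1/2}$-net with $O(T^{(d-2)/2})$ points. Thus $\mathbf k$ satisfies (1.4.1) for some $\alpha$ in one of the nets. Summing (1.4.2) over the nets gives the bound $T^{(d-2)/2+3d/2+\varepsilon}=T^{2d-1+\varepsilon}$. ∎
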